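\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\C}{\mathfrak{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\rest}{\!\upharpoonright\!}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\cl}{cl}
\newcommand{\pf}{\noindent{\em Proof.} }
\newcommand{\epf}{\hfill$\blacksquare$\medskip}
\newcommand{\clm}[1]{\medskip\noindent{\bf Claim #1.} }
\newcommand{\pfc}[1]{\medskip\noindent{\em Proof of Claim #1.} }
\newcommand{\epfc}{\hfill$\square$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
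\newtheorem{example}[theorem]{Example}
\newtheorem{mainthm}{Theorem}
\newtheorem{oldconj}{Conjecture}
\renewcommand{\theoldconj}{\Alph{oldconj}}

\title{Coset equivalence relations and Lascar strong types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which Borel cardinalities occur as spaces of Lascar strong types in countable theories. The Lascar groups are exactly the quotients of compact Polish groups by normal $F_\sigma$ subgroups, both topologically and in the sense of Borel cardinality. The spaces of Lascar strong types inside a KP strong type are, up to Borel equivalence, exactly the coset spaces of an explicit class of dense $F_\sigma$ subgroups. In particular $E_1$, $E_2$, all the $\ell^p$ and continuum many pairwise incomparable relations occur. On the other hand, an essentially countable space of Lascar strong types is Borel reducible to $E_0$. This refutes the conjecture of Krupi\'nski, Pillay and Solecki that every non-smooth $K_\sigma$ equivalence relation occurs. We also refute their conjecture that the Lascar group is at least as complex as the Lascar strong types of any tuple.
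\end{abstract}
\footnotetext{2020 Mathematics Subject Classification: 03C45, 03E15, 22C05}
\footnotetext{Key words and phrases: Lascar group, Borel reducibility, quasi-homomorphism}

\setcounter{section}{-1}
\section{Introduction}

Let $T$ be a complete countable theory, possibly many-sorted, with monster model $\C$. On countable tuples from $\C$ there is a finest bounded invariant equivalence relation $E_L$, and a finest bounded $\emptyset$-type-definable one $E_{KP}$. Their classes are the {\em Lascar strong types} and the {\em KP strong types}. The latter form compact Hausdorff spaces. But if $X$ is a single $E_{KP}$-class, the logic topology on $X/E_L$ is trivial, and some other structure is needed to tell such quotients apart.

Krupi\'nski, Pillay and Solecki \cite{KPS} found this structure in descriptive set theory. The relation $E_L\rest X$ descends to a $K_\sigma$ equivalence relation on a compact space of types over a countable model. They proved that its {\em Borel cardinality}, that is, its class under Borel bi-reducibility $\sim_B$, is independent of the model. They did the same for the Lascar group $Gal_L(T)$ and for the kernel $Gal_0(T)$ of the map $Gal_L(T)\to Gal_{KP}(T)$. In all the non-trivial examples that they computed, the result was either $E_0$, the least non-smooth Borel equivalence relation, or $\ell^\infty$, the greatest $K_\sigma$ one.

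Their first conjecture, that $E_L\rest X$ is trivial or non-smooth, was proved by Kaplan, Miller and Simon \cite{KMS} and extended to other strong types in \cite{KPR}. This paper is about two more. For a countable tuple $a$, write $E^a_L$ for the restriction of $E_L$ to the realizations of $tp(a)$, and $F^a_L$ for its restriction to the $E_{KP}$-class of $a$.

\begin{oldconj}[{\cite[Conjecture 2]{KPS}}]\label{conjA}
Every non-smooth $K_\sigma$ equivalence relation is Borel equivalent to $F^a_L$ for some $T$ and $a$.
\end{oldconj}

\begin{oldconj}[{\cite[Conjectures 5.6 and 5.7]{KPS}}]\label{conjB}
One always has $E^a_L\leq_B Gal_L(T)$ and $F^a_L\leq_B Gal_0(T)$. More generally, $E^a_L\leq_B E^b_L$ and $F^a_L\leq_B F^b_L$ whenever $a$ is a subtuple of $b$.
\end{oldconj}

The closest earlier work is that of Krupi\'nski and Rzepecki \cite{KR}. They showed that $Gal_L(T)$ is, as a topological group, the quotient of a compact Polish group by a normal $F_\sigma$ subgroup. Assuming NIP, they also showed that $Gal_L(T)$ and $E^a_L$ are Borel equivalent to coset spaces of this compact group. They record as open the question whether Lascar strong types can have any non-smooth Borel cardinality other than $E_0$ and $\ell^\infty$. In the converse direction, it was known that every compact group is a Lascar group \cite{Zi}.

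We remove the NIP assumption, identify the subgroups which appear, and prove that all of them do appear.

\begin{definition}\label{admissible}
Let $G$ be a compact Polish group and $N$ a normal $F_\sigma$ subgroup. A map $\phi$ from an abstract group $\Lambda$ to $G$ is an $N$-quasi-homomorphism if all its defects $\phi(bb')^{-1}\phi(b)\phi(b')$ lie in one compact subset of $N$. The subgroups of the form $N\,\overline{\phi[\Lambda]}$, for such $\phi$, are called $N$-admissible. A subgroup is admissible if it is $N$-admissible for some $N$.
\end{definition}

For example, $NK$ is $N$-admissible for each closed subgroup $K$, and every $F_\sigma$ subgroup of an abelian $G$ is admissible. We write $G/H$ also for the relation of lying in the same left coset of $H$.

\begin{mainthm}\label{thm1}
(i) For every $T$ there are a compact Polish group $G$ and a normal $F_\sigma$ subgroup $N$ such that $Gal_L(T)\cong G/N$ as topological groups, $Gal_L(T)\sim_B G/N$ and $Gal_0(T)\sim_B\overline N/N$. Every such pair $(G,N)$ arises in this way from some $T$.\\
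(ii) A Borel equivalence relation is Borel equivalent to some $F^a_L$ if and only if it is Borel equivalent to $G/H$ for a compact Polish group $G$ and a dense admissible subgroup $H$. The same holds for $E^a_L$ with the word ``dense'' omitted.
\end{mainthm}

So the relation $E_I$ occurs for every $F_\sigma$ ideal $I$ on $\N$ containing the finite sets, and the Borel cardinalities of Lascar strong types include an antichain of size continuum (Corollary \ref{ideals}). Nevertheless, Conjecture \ref{conjA} fails throughout the countable Borel equivalence relations above $E_0$.

\begin{mainthm}\label{thm2}
If $E^a_L$ or $F^a_L$ is Borel reducible to a countable Borel equivalence relation, then it is Borel reducible to $E_0$. In particular, Conjecture \ref{conjA} is false.
\end{mainthm}

\begin{mainthm}\label{thm3}
There are $T$ and an element $a$ such that $Gal_L(T)=Gal_0(T)\leq_B\ell^1$, while $E^a_L=F^a_L\nleq_B\ell^1$. Thus every assertion of Conjecture \ref{conjB} is false.
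\end{mainthm}

The compact group in Theorem \ref{thm1} is obtained from an Ellis group, as in \cite{KPR,KR}. The idea of tracking uniformly bounded errors, so that one gets a quasi-homomorphism to this group, is due to Hrushovski \cite{Hr}, and was carried over to Ellis groups by Krupi\'nski and Pillay \cite{KP}. The main new ingredient is the construction of theories for the converse. It replaces the ``affine copy'' of a definable group (see \cite{GiNe}) by a principal bundle over a generic tree, in which parallel transport picks up a prescribed error at each turn.

Section 1 collects the facts that we quote. In Section 2 we attach a compact group to a theory, and in Section 3 a theory to a compact group; together they give Theorem \ref{thm1}. Theorem \ref{thm2} is proved in Section 4. Section 5 contains the new examples, the proof of Theorem \ref{thm3}, and some questions.

\section{Preliminaries}

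We begin with descriptive set theory and topological groups. A Borel equivalence relation is {\em countable} if its classes are countable. For $1\leq p\leq\infty$, $\ell^p$ also denotes the coset relation $\R^\N/\ell^p$. The first fact is \cite[Fact 1.7]{KPS}.

\begin{fact}\label{section}
The pullback of a Borel equivalence relation $F$ along a continuous surjection of compact Polish spaces is Borel equivalent to $F$.
\end{fact}

The next four facts are needed only in Section 4.

\begin{fact}[{Mackey \cite[Theorem 7.1]{Ma}}]\label{mackey}
Suppose a standard Borel group carries a non-zero finite measure whose null sets are preserved by right translations. Then its Borel structure comes from a locally compact second countable group topology.
\end{fact}

\begin{fact}[{Freudenthal, Weil; see \cite[16.4.6]{Di}}]\label{FW}
A connected locally compact group with a continuous injective homomorphism to a compact group is isomorphic to the product of some $\R^e$ and a compact group.
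\end{fact}

\begin{fact}[Kechris \cite{Ke}]\label{lacunary}
For a Borel right action of a locally compact second countable group on a standard Borel space, there are a Borel set $Y$ meeting every orbit and a neighborhood $U$ of $1$ such that $yU\cap Y=\{y\}$ for all $y\in Y$.
\end{fact}

A graph has {\em polynomial growth} if the sizes of all its balls of radius $k$ are bounded by one polynomial in $k$. Bernshteyn and Yu \cite{BY} proved that such Borel graphs have finite Borel asymptotic dimension. By \cite[Theorem 1.10]{CJMST}, an increasing union of them is therefore hyperfinite, and by \cite[Theorem 7.1]{DJK} we get the following.

\begin{fact}\label{union}
The connectedness relation of the union of an increasing sequence of Borel graphs of polynomial growth is Borel reducible to $E_0$.
\end{fact}

Here are the elementary properties of admissible subgroups. We call a subset of a group {\em normal} if it is symmetric, contains $1$ and is closed under conjugation.

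\begin{lemma}\label{basic}
Let $N$ be a normal $F_\sigma$ subgroup of a compact Polish group $G$.\\
(i) Every compact subset of $N$ is contained in a compact normal set $S$ which generates $N$ as an abstract group.\\
(ii) If $\phi\colon\Lambda\to G$ is an $N$-quasi-homomorphism, then $H=N\,\overline{\phi[\Lambda]}$ is an $F_\sigma$ subgroup of $G$, and it is also admissible in $\overline H$.
\end{lemma}
\pf (i) It is enough to find one compact generating set, since we can then add the given set and close under inverses and conjugation. Write $N=\bigcup_n C_n$ with $C_n$ compact, and let $G=U_0\supseteq U_1\supseteq\dots$ be a basis of closed neighborhoods of $1$. Choose finite $F_n\subseteq N\cap U_n$ with $N\cap U_n\subseteq F_nU_{n+1}$, and put $F_n'=F_0\cdots F_{n-1}$. Then $N=F_n'(N\cap U_n)$. So $C_n\subseteq F'_nC_n'$, where $C_n'=(F_n')^{-1}C_n\cap U_n$. The set $\{1\}\cup\bigcup_n(F_n\cup C_n')$ is compact and generates $N$.

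(ii) Take $S$ as in (i) containing the defects. Then $\phi(1)\in S$ and $\phi(b)^{-1}\in\phi(b^{-1})S^2$. So $K=\overline{\phi[\Lambda]}$ satisfies $KK\subseteq KS$ and $K^{-1}\subseteq KS^2$, and $NK$ is a subgroup. The rest is clear.
\epf

Next we recall the Ellis group of a discrete group $\Gamma$; see \cite[Chapter IX]{Gl} or \cite[Appendix A]{Rz}. Multiplication extends to a semigroup operation on $\beta\Gamma$ for which the maps $p\mapsto pq$ ($q\in\beta\Gamma$) and $p\mapsto\sigma p$ ($\sigma\in\Gamma$) are continuous.

\begin{fact}\label{ellis}
There are a minimal left ideal $\M\subseteq\beta\Gamma$ and an idempotent $u\in\M$. The set $\M$ is a minimal closed $\Gamma$-invariant set, and $u\M$ is a group with identity $u$. For $A\subseteq u\M$, let $u\circ A$ be the set of limits of nets $\sigma_ia_i$ with $\sigma_i\in\Gamma$, $\sigma_i\to u$ and $a_i\in A$. It is closed and contains $A$. The formula
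$$\cl_\tau(A)=u\M\cap(u\circ A)=u(u\circ A)$$
defines a compact $T_1$ topology $\tau$ on $u\M$, in which multiplication is separately continuous. The intersection $H(u\M)$ of the $\tau$-closures of the $\tau$-neighborhoods of $u$ is a normal subgroup, and $u\M/H(u\M)$ is a compact Hausdorff topological group.
\end{fact}

Finally, the model theory. Put $\Gamma=Aut(\C)$, and let $\Sigma$ be the normal subset of $\Gamma$ consisting of the automorphisms that fix some small elementary substructure pointwise. It generates $Autf_L(\C)$, and $Gal_L(T)=\Gamma/Autf_L(\C)$. Fix a countable $M\prec\C$ with an enumeration $m$. Let $Z$ be the space of types over $M$ extending $tp(m)$, and let $t\colon\Gamma\to Z$ be the surjection $t(\sigma)=tp(\sigma(m)/M)$. The following is standard; see \cite{CLPZ,Zi}.

\begin{fact}\label{lascar}
(i) $E_L$ is the orbit relation of $Autf_L(\C)$. The relation of having the same type over some model is $\emptyset$-type-definable.\\
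(ii) The map $\Gamma\to Gal_L(T)$ factors through $t$, giving a surjection $z\mapsto[z]$ from $Z$ to $Gal_L(T)$. The topology on $Gal_L(T)$ is the quotient topology.\\
(iii) $Gal_0(T)$ is the closure of the identity. The $E_{KP}$-class of a tuple $a$ is the union of the Lascar strong types in the $Gal_0(T)$-orbit of $[a]_{E_L}$.
\end{fact}

The Borel cardinality of $Gal_L(T)$ is that of the relation $[z]=[z']$ on $Z$. The Borel cardinality of $Gal_0(T)$ is that of its restriction to the preimage of $Gal_0(T)$. The relations $E^a_L$ and $F^a_L$ are regarded as relations on the corresponding closed sets of types over $M$. None of these Borel cardinalities depends on $M$ \cite[Sections 2 and 5]{KPS}.

\section{$\pmb{E_L}$ as a coset equivalence relation}

In this section we prove the ``only if'' half of Theorem \ref{thm1}. Both halves go through the following notion, which says that $G/N$ and $Gal_L(T)$ are definably isomorphic in the sense of \cite[Section 6]{KPS}.

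\begin{definition}
A presentation of $Gal_L(T)$ is an epimorphism $r$ from a compact Polish group $G$ to $Gal_L(T)$ for which there is a closed set $R\subseteq G\times Z$, projecting onto both factors, with $r(g)=[z]$ for all $(g,z)\in R$. For a countable tuple $a$, we let $H_a\leq G$ be the preimage under $r$ of the stabilizer of $[a]_{E_L}$.
\end{definition}

By Fact \ref{lascar}(i), this stabilizer is the image of $Aut(\C/a)$ in $Gal_L(T)$.

\begin{lemma}\label{transfer}
A presentation with kernel $N$ induces an isomorphism of topological groups $G/N\to Gal_L(T)$. Moreover,
$$Gal_L(T)\sim_B G/N,\quad Gal_0(T)\sim_B\overline N/N,\quad E^a_L\sim_B G/H_a,\quad F^a_L\sim_B\overline{H_a}/H_a.$$
\end{lemma}
\pf The projections from $R$ to $G$ and $Z$ are continuous surjections of compact Polish spaces, and the two equivalence relations have the same pullback to $R$. So the quotient topologies agree, $r^{-1}[Gal_0(T)]=\overline N$, and Fact \ref{section} gives the first two equivalences.

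The set of pairs $(t(\sigma),tp(\sigma(a)/M))$ is closed, being a continuous image of the space of types over $M$ extending $tp(ma)$. Composing it with $R$, we get a closed relation $R_a$ between $G$ and the space of types over $M$ extending $tp(a)$. It projects onto both, and $(g,tp(a'/M))\in R_a$ implies $[a']_{E_L}=r(g)[a]_{E_L}$. This gives the third equivalence in the same way. By Fact \ref{lascar}(iii), the $E_{KP}$-class of $a$ corresponds under $R_a$ to $\overline NH_a$. Since the class is type-definable, $\overline NH_a$ is closed, so it equals $\overline{H_a}$. The last equivalence follows.
\epf

Let $d(\sigma,\sigma')$ be the least $n$ with $\sigma^{-1}\sigma'\in\Sigma^n$, or $\infty$ if there is none. This is a bi-invariant metric on $\Gamma$. If $t(\sigma)=t(\sigma')$, then $\sigma'\in Aut(\C/M)\,\sigma\,Aut(\C/M)$, so $d(\sigma,\sigma')\leq2$.

\begin{lemma}\label{closed}
For every $n$, the following subsets of $Z^2$ and $Z^3$ are closed:
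\begin{align*}
\Delta_n&=\{(t(\sigma),t(\sigma'')):d(\sigma,\sigma'')\leq n\},\\
\Pi_n&=\{(t(\sigma),t(\sigma'),t(\sigma'')):d(\sigma\sigma',\sigma'')\leq n\}.
\end{align*}
\end{lemma}
\pf Consider the triples $(m_1,m_2,m_3)$ of realizations of $tp(m)$ such that $m_3$ is the image of $m_2$ under an element of $\Sigma^n$. They form a type-definable set by Fact \ref{lascar}(i). They are exactly the triples $(\sigma(m),\sigma\sigma'(m),\sigma''(m))$ with $d(\sigma\sigma',\sigma'')\leq n$. The types $t(\sigma)$, $t(\sigma')$ and $t(\sigma'')$ are given by $tp(mm_1)$, $tp(m_1m_2)$ and $tp(mm_3)$. So $\Pi_n$ is a continuous image of a closed set of types over $M$. For $\Delta_n$, add the condition $m_1=m_2$.
\epf

\begin{proposition}\label{structure}
For every $T$, the group $Gal_L(T)$ has a presentation whose kernel $N$ is $F_\sigma$ and for which $H_a$ is $N$-admissible for every countable tuple $a$.
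\end{proposition}
\pf Extend $t$ continuously to $\beta\Gamma$. For each $p\in\beta\Gamma$ choose $p^\flat\in\Gamma$ with $t(p^\flat)=t(p)$, taking $p^\flat=p$ when $p\in\Gamma$. Passing to the limit first in $q$ and then in $p$, we see that $(t(p),t(q),t(pq))\in\Pi_0$ for all $p,q\in\beta\Gamma$. Hence
\begin{equation}\label{six}
d(p^\flat q^\flat,(pq)^\flat)\leq6,
\end{equation}
and $\theta(p)=[t(p)]$ is a semigroup homomorphism from $\beta\Gamma$ to $Gal_L(T)$. Take $\M$ and $u$ as in Fact \ref{ellis}. By (\ref{six}), $d(u^\flat,1)\leq6$, and so
\begin{equation}\label{twentyfour}
d((u\sigma u)^\flat,\sigma)\leq24\quad\mbox{for all }\sigma\in\Gamma.
\end{equation}

Let $\pi\colon u\M\to G_1=u\M/H(u\M)$ be the quotient map. Bars will denote closures in $\beta\Gamma$. Put $Y=\overline{u\M}\subseteq\M$, and define $\psi\colon Y\to G_1$ by $\psi(p)=\pi(up)$.

\clm1 $\psi$ is continuous.

\pfc1 For $A\subseteq u\M$ we have $\overline A\subseteq u\circ A$, so $u\overline A\subseteq\cl_\tau(A)$. Let $O$ be an open neighborhood of $\psi(p)$, with closure $O'$ in $G_1$. The $\tau$-closed sets $A=\pi^{-1}[G_1\setminus O]$ and $A'=\pi^{-1}[O']$ cover $u\M$. Then $p\notin\overline A$, and the neighborhood $Y\setminus\overline A\subseteq\overline{A'}$ of $p$ is mapped into $O'$. As $G_1$ is regular, we are done.
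\epfc

\clm2 If $\psi(p)=\psi(p')$, then $\theta(p)=\theta(p')$.

\pfc2 For $f\in u\M$, let $Z_f$ be the closed set $\{z:(t(f),z)\in\Delta_{12}\}$. We first observe that if $f\in\cl_\tau(A)$, then $t[\overline A]$ meets $Z_f$. Indeed, $f=\lim\sigma_ia_i$ with $\sigma_i\to u$, and we can assume that $a_i\to a\in\overline A$. Then $(t(u),t(a),t(f))\in\Pi_0$. So $d(u^\flat a^\flat,f^\flat)\leq6$, and $d(a^\flat,f^\flat)\leq12$.

Put $f=up$ and $f'=up'$, and suppose $\theta(p)\neq\theta(p')$. Then $Z_f$ and $Z_{f'}$ are disjoint, so there is a clopen $O\supseteq Z_f$ disjoint from $Z_{f'}$. Let $A=u\M\cap t^{-1}[O]$. By the observation, $f\notin\cl_\tau(u\M\setminus A)$ and $f'\notin\cl_\tau(A)$. So $A$ is a $\tau$-neighborhood of $f$ whose $\tau$-closure omits $f'$. Hence $f'\notin fH(u\M)$, that is, $\psi(p)\neq\psi(p')$.
\epfc

\clm3 There is a closed normal subgroup $L$ of $G_1$, with $G_1/L$ metrizable, such that $\psi(p)L=\psi(p')L$ implies $\theta(p)=\theta(p')$.

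\pfc3 For clopen $O\subseteq Z$, let $C_O$ be the compact set $\psi[Y\cap t^{-1}[O]]$. Whenever $C_O\cap C_{O'}=\emptyset$, choose a neighborhood $U$ of $1$ with $C_OU\cap C_{O'}=\emptyset$. We have chosen countably many neighborhoods. By the Peter--Weyl theorem, they all contain one closed normal subgroup $L$ with metrizable quotient.

Suppose $\psi(p)L=\psi(p')L$. Then $C_O$ meets $C_{O'}$ for all clopen $O\ni t(p)$ and $O'\ni t(p')$. By compactness, there are $q,q'\in Y$ with $t(q)=t(p)$, $t(q')=t(p')$ and $\psi(q)=\psi(q')$. Now apply Claim 2.
\epfc

Put $G=G_1/L$, and regard $\psi$ as a map to $G$. Its restriction to $u\M$ is an epimorphism. So $r(\psi(p))=\theta(p)$ defines a homomorphism $r\colon G\to Gal_L(T)$. Its kernel $N$ is the union of the compact sets
$$N_n=\psi[\{p\in Y:(t(p),t(1))\in\Delta_n\}].$$
Define $\phi\colon\Gamma\to G$ by $\phi(\sigma)=\psi(u\sigma u)$, and let
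$$R=\{(\psi(p),z):p\in Y,\ (t(p),z)\in\Delta_{24}\}.$$
This set is closed, and $r(g)=[z]$ on it. It contains all the pairs $(\psi(p),t(p))$ and, by (\ref{twentyfour}), all the pairs $(\phi(\sigma),t(\sigma))$. So $r$ is a presentation.

A defect of $\phi$ has the form $\psi(f)$, where $f\in u\M$ and $(u\sigma\sigma'u)f=(u\sigma u)(u\sigma'u)$. Call this product $p$. By (\ref{six}) and (\ref{twentyfour}), $d(p^\flat,\sigma\sigma'f^\flat)\leq30$ and $d(p^\flat,\sigma\sigma')\leq54$. Hence $\psi(f)\in N_{84}$, and $\phi$ is an $N$-quasi-homomorphism.

Finally, let $\Lambda=Aut(\C/a)$, so that $H_a=N\phi[\Lambda]$. The set $t[\Lambda]=\{tp(m'/M):m'\equiv_am\}$ is closed. So every $g\in\overline{\phi[\Lambda]}$ is $R$-related to a point of $t[\Lambda]$, and therefore lies in $H_a$. Thus $H_a=N\,\overline{\phi[\Lambda]}$.
\epf

\section{Realizing quotients of compact groups}

This section is devoted to the converse of Proposition \ref{structure}.

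\begin{proposition}\label{realization}
Let $G$ be a compact Polish group, $N$ a normal $F_\sigma$ subgroup and $H$ an $N$-admissible subgroup. There are a complete countable theory $T$, a presentation $r\colon G\to Gal_L(T)$ with kernel $N$, and an element $a$ with $H_a=H$.
\end{proposition}

Theorem \ref{thm1} follows at once from Propositions \ref{structure} and \ref{realization} and Lemmas \ref{basic}(ii) and \ref{transfer}.

The proof has two steps. We first encode $G$, $N$ and $H$ in a countable group with extra structure. We then build over this group a bundle whose automorphisms account for exactly $G/N$.

\medskip

Write $H=N\,\overline{\phi[\Lambda]}$. Passing to a countable subgroup of $\Lambda$ whose image has the same closure, and then to a free group mapping onto it, we can assume that $\Lambda$ is countable and free. Now redefine $\phi$ at $1$ and at one member of each pair $\{b,b^{-1}\}$, so that $\phi(1)=1$ and $\phi(b^{-1})=\phi(b)^{-1}$. By the proof of Lemma \ref{basic}(ii), this changes the values of $\phi$ by factors from a compact normal subset of $N$. So $\phi$ is still an $N$-quasi-homomorphism, and $H$ is unchanged. Fix a compact normal set $S$ which generates $N$ and contains the defects of $\phi$. Fix also a countable dense subgroup $A_0$ of $G$ containing $\phi[\Lambda]$ and a dense subset of $S$.

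Let $A$ be a countable group with $A_0\leq A\leq G$, and let $D$ be the free product $A*\Lambda$. Following Rolli \cite{Ro}, define $q\colon D\to A$ as follows: write an element in normal form, apply $\phi$ to its letters from $\Lambda$, and multiply out in $A$. When two normal forms are multiplied, some inverse letters cancel and then at most two letters merge. Hence
$$q(x^{-1})=q(x)^{-1}\quad\mbox{and}\quad q(xy)\in q(x)q(y)S.$$
Let $W$ be the union of the conjugates of $q^{-1}[S]$ in $D$. It is a normal set with $q[W]\subseteq S^3$ and $A\cap S\subseteq W$. Also $D=AW$, because $q(x)^{-1}x\in q^{-1}[S]$ for every $x$.

Let $\D_A$ be the group $D$ with predicates for $A$, $\Lambda$, $W$ and the sets $q^{-1}[U]$, where $U$ ranges over a fixed countable basis of $G$. This structure may be wild, and we have to make sure that its bounded quotients do not see more than the topology of $G$. A random choice of $A$ achieves this. The idea is the familiar one that definable sets of random reals are measurable.

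\begin{lemma}\label{random}
The group $A$ can be chosen with the following property. For every finite set $\Phi$ of formulas in one variable with parameters from $\D_A$, there is a neighborhood $U$ of $1$ in $G$ such that each element of $A\cap U$ equals $g^{-1}h$ for some $g,h\in A$ satisfying the same formulas from $\Phi$.
\end{lemma}
\pf Let $g_0,g_1,\dots$ be independent elements of $G$, distributed according to the Haar measure $\mu$, and let $A=\langle A_0,g_0,g_1,\dots\rangle$. Every element of $D$ is the value of one of the countably many words in $A_0$, $\Lambda$ and the letters $g_i$. The truth value of a formula at a tuple of words is a Borel function of $(g_i)_i$. Indeed, the normal form of a word is found by testing finitely many equations in $G$, and the quantifiers, including the one in the definition of $W$, range over words.

So it suffices to show that the property holds almost surely for a fixed $\Phi$ whose parameters are words. By Fubini's theorem we can fix the finitely many $g_i$ occurring in these words and absorb them into $A_0$. Thus we assume that the parameters lie in $A_0*\Lambda$.

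Let $\chi_A\colon A\to2^\Phi$ give the truth values of the formulas from $\Phi$. This function depends only on the subgroup $A$, and not on the sequence generating it. So for fixed $g_0$, the value $\chi_A(g_0)$ is a symmetric function of $g_1,g_2,\dots$. By the Hewitt--Savage zero-one law, there is a Borel map $\chi\colon G\to2^\Phi$ such that $\chi_A(g_0)=\chi(g_0)$ almost surely.

Let $w$ be a word in $A_0$ and the $g_j$ with $j\neq i$. Replacing $g_i$ by $g_iw$, and then exchanging the coordinates $0$ and $i$, preserves both the measure and the group $A$. Therefore, almost surely,
$$\chi_A(g_iw)=\chi(g_iw)\quad\mbox{for all such $i$ and $w$.}$$
Let $Y$ be a fiber of $\chi$ of positive measure. The set $U=\{x\in G:\mu(Y\cap Yx^{-1})>0\}$ is an open neighborhood of $1$. Fix a word $w$ in $A_0$ and the $g_j$, and condition on the letters occurring in it. If $w\in U$, then almost surely one of the remaining $g_i$ lies in $Y\cap Yw^{-1}$. Then $w=g_i^{-1}(g_iw)$ and $\chi_A(g_i)=\chi_A(g_iw)$.
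\epf

Fix such an $A$, and let $\D$ be $\D_A$ with all elements named by constants. Stars will denote interpretations in a monster model. For $g\in D^*$, consider the sets $\overline{q[Y]}$, where $Y\subseteq D$ is definable and $g\in Y^*$. Since the sets $q^{-1}[U]$ are definable, they have exactly one common point, which we call $\st(g)$. It depends only on $tp(g)$, and does so continuously.

By saturation, for any definable $Y\subseteq D^k$, the coordinatewise image of $Y^*$ under $\st$ is the closure of the coordinatewise image of $Y$ under $q$. In particular:
\begin{itemize}
\item $\st(gh)\in\st(g)\st(h)S$, and the restriction of $\st$ to $A^*$ is a homomorphism onto $G$;
\item $S\subseteq\st[A^*\cap W^*]$ and $\st[W^*]\subseteq S^3$;
\item $\st[\Lambda^*]=\overline{\phi[\Lambda]}$.
\end{itemize}
So $\varepsilon(g)=\st(g)N$ defines an epimorphism $\varepsilon\colon D^*\to G/N$.

\begin{lemma}\label{kernel}
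The kernel of $\varepsilon$ is generated by $W^*$ and the elements $g^{-1}h$ with $g\equiv h$.
\end{lemma}
\pf These elements clearly lie in the kernel. As $D^*=A^*W^*$, it remains to consider $x\in A^*$ with $\st(x)\in N$. Write $\st(x)=s_1\cdots s_n$ with $s_i\in S$, and choose $x_i\in A^*\cap W^*$ with $\st(x_i)=s_i$. Then $y=(x_1\cdots x_n)^{-1}x$ has $\st(y)=1$. So $y\in(A\cap q^{-1}[U])^*$ for every basic neighborhood $U$ of $1$. By Lemma \ref{random} and compactness, $y=g^{-1}h$ with $g\equiv h$.
\epf

We come to the second step. A finite tree is regarded as a structure with its ternary median operation. A non-empty subset closed under medians is then again a tree, in which two points are adjacent when no other point of the subset lies between them. The median closure of $n$ points has at most $2n$ points. The {\em branches} at a vertex are the components left after removing it.

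\begin{definition}
A weighting of a finite tree $V$ is a map $c\colon V^2\to D$ such that $c(x,x)=1$, $c(y,x)=c(x,y)^{-1}$, and, whenever $y$ lies strictly between $x$ and $z$,
$$c(x,z)=c(x,y)\,\omega\,c(y,z),$$
where $\omega$ belongs to $W$ and depends only on $y$ and on the branches at $y$ containing $x$ and $z$. We call $\omega$ the weight of this turn at $y$. Weightings with values in $D^*$ are defined in the same way, using $W^*$.
\end{definition}

To give a weighting is the same as to choose freely weights in $D$ for the oriented edges and weights in $W$ for the oriented turns, with reversal corresponding to inversion. Then $c(x,z)$ is the product of all the weights along the path from $x$ to $z$. A weighting restricts to a weighting of any subset closed under medians. Since $W$ is normal, we have two further properties. First, if $c$ is a weighting, then so is
\begin{equation}\label{gauge}
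(x,y)\mapsto\gamma(x)^{-1}c(x,y)\gamma(y)
\end{equation}
for any $\gamma\colon V\to D$. Second, splitting each factor at the median of $x,y,z$ gives
\begin{equation}\label{triangle}
c(x,y)c(y,z)c(z,x)\in W^3.
\end{equation}

\begin{lemma}\label{AP}
The finite weighted trees form a Fra\"{\i}ss\'e class.
\end{lemma}
\pf There are countably many of them up to isomorphism, and any two can be joined by an edge. For amalgamation, let $V_0$ be a common substructure of $V_1$ and $V_2$. Each $V_i$ is obtained from $V_0$ by subdividing edges and then attaching trees at vertices. Orient the edges of $V_0$. On each edge place first the new points from $V_1$ and then those from $V_2$, and attach all the trees. Both $V_i$ are closed under medians in the resulting tree.

Keep all the turn weights from $V_1$ and $V_2$. The only other turns are at vertices of $V_0$, between a tree attached from $V_1$ and one attached from $V_2$; give them weight $1$. Keep also the weights of the edges that come from $V_1$ or $V_2$.

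The remaining edges arise when an edge $xy$ of $V_0$ is subdivided on both sides. Such an edge joins the last point $v_1$ from $V_1$ to the first point $v_2$ from $V_2$. Give it the unique weight for which the product along the path from $x$ to $y$ is $c(x,y)$. By cancellation, the product from $v_1$ to $y$ is then the weight of the edge $v_1y$ in $V_1$, and the product from $x$ to $v_2$ is the weight of the edge $xv_2$ in $V_2$. So the new weighting extends both given ones.
\epf

Let $(V,c)$ be the Fra\"{\i}ss\'e limit. We define a countable structure $M$ with four sorts:
\begin{itemize}
\item $\D$, with all its structure;
\item $V$, with the median operation only;
\item $P=V\times D$, with the projection to $V$, the right action $(v,g)h=(v,gh)$ of $D$, and the map $c\colon P^2\to D$ given by $c((v,g),(v',g'))=g^{-1}c(v,v')g'$;
\item the set $P/\Lambda$ of $\Lambda$-orbits, with the quotient map from $P$.
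\end{itemize}
Note that the section $V\times\{1\}$ is not named. Let $T=Th(M)$, and let $\C\succ M$ be a monster model.

A {\em frame} is a finite subset of $P^*$, possibly empty, which projects injectively onto a set closed under medians. By (\ref{gauge}), a non-empty frame is a weighted tree under $c$. Every frame extends to a frame whose projection contains any given vertex. We also have the following extension property.
\begin{itemize}
\item[(E)] Every finite $D^*$-weighted tree extending a frame $F$ is isomorphic over $F$ to a frame.
\end{itemize}
Indeed, the corresponding statement holds in $M$, by the extension property of $(V,c)$ and (\ref{gauge}). For each pair of underlying trees it is a first order sentence.

\begin{lemma}\label{QE}
Let $\bar x$ and $\bar x'$ enumerate frames such that $x_i\mapsto x_i'$ is an isomorphism of the underlying trees, and let $\bar g$, $\bar g'$ be finite tuples from $D^*$. Suppose that $((c(x_i,x_j))_{i,j},\bar g)$ and $((c(x'_i,x'_j))_{i,j},\bar g')$ have the same type in $Th(\D)$. Then $\bar x\bar g\equiv\bar x'\bar g'$.
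\end{lemma}
\pf We have $c(x_ih,x_jh')=h^{-1}c(x_i,x_j)h'$. Moreover, $x_ih$ and $x_jh'$ are equal iff $i=j$ and $h=h'$, and they are in the same $\Lambda^*$-orbit iff $i=j$ and $h^{-1}h'\in\Lambda^*$. It follows that $\bar x\bar g$ and $\bar x'\bar g'$ satisfy the same atomic formulas.

It remains to check the back-and-forth property. Given an element of $\C$, extend $\bar x$ to a frame $\bar y$ and $\bar g$ to a tuple $\bar h$ so that the element is a term in $\bar y\bar h$. By saturation of $D^*$, extend the primed tuple in the statement to one with the same type in $Th(\D)$ as $((c(y_i,y_j))_{i,j},\bar h)$. Its first part is a weighting of the tree underlying $\bar y$ which extends the weighting of $\bar x'$. By (E), it is realized by a frame extending $\bar x'$.
\epf

In particular, all elements of $P^*$ have the same type, and $\equiv$ on $D^*$ has the same meaning in $T$ as in $Th(\D)$.

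\begin{lemma}\label{point}
For every $z\in P^*$, $Aut(\C/z)\subseteq Autf_L(\C)$.
\end{lemma}
\pf Let $\sigma$ fix $z$. Choose a countable $M'\prec\C$ with $z\in M'$ and $\sigma[M']=M'$, and let $m'$ enumerate it. Pick $v_0\in V$. By (E) and compactness, we can glue a copy of $V\times\{1\}$ to $M'$ by identifying $(v_0,1)$ with $z$, using new branches at the vertex of $z$ and giving weight $1$ to the turns between old and new branches. Extending equivariantly, we obtain an embedding $j\colon M\to\C$ which is the identity on $D$ and sends $(v_0,1)$ to $z$. For all $x\in P(M')$ and $y\in j[P]$, the median of the vertices of $x,z,y$ is the vertex of $z$, and
$$c(x,y)=c(x,z)c(z,y).$$
By Lemma \ref{QE}, $j$ is elementary.

Let $F_1\subseteq M'$ and $F_2\subseteq j[M]$ be frames containing $z$. Then $F_1\cup F_2$ and $\sigma[F_1]\cup F_2$ are frames with the same underlying tree. The weights of $F_2$ lie in $D$, which $\sigma$ fixes pointwise. So by the displayed formula, $\sigma$ takes the weights of the first frame to those of the second. Lemma \ref{QE} now shows that $m'$ and $\sigma(m')$ have the same type over $j[M]$. Hence $\sigma\in Aut(\C/j[M])\,Aut(\C/M')$.
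\epf

For $x,y\in P^*$, put $\delta(x,y)=\varepsilon(c(x,y))\in G/N$. This map is invariant under $Aut(\C)$. By (\ref{triangle}), it satisfies $\delta(x,y)\delta(y,z)=\delta(x,z)$.

\begin{lemma}\label{EL}
For $x,y\in P^*$, $xE_Ly$ if and only if $\delta(x,y)=1$.
\end{lemma}
\pf If $x$ and $y$ have the same type over a model, take $z\in P^*$ in that model. Then $\delta(z,x)=\delta(z,y)$, so $\delta(x,y)=1$. This gives the implication from left to right.

Conversely, let $\delta(x,y)=1$, and assume first that $x$ and $y$ lie over distinct vertices. By Lemma \ref{kernel}, $c(x,y)$ is a product of elements of the form $g^{-1}wh$ with $g\equiv h$ and $w\in W^*$. Using (E), subdivide the edge $xy$ according to this product, with turn weights $1$. This reduces the problem to the case $c(x,y)=g^{-1}wh$. By (E) again, there is $z$ between $x$ and $y$ with $c(z,x)=g$, $c(z,y)=h$ and turn weight $w$. Then $x\equiv_zy$ by Lemma \ref{QE}, and so $xE_Ly$ by Lemma \ref{point}.

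If $x$ and $y$ lie over the same vertex, choose $z$ over another vertex with $c(x,z)=1$, and apply the first case to $(x,z)$ and $(z,y)$.
\epf

\noindent{\em Proof of Proposition \ref{realization}.} Fix $x_0\in P$, and define $\rho\colon Aut(\C)\to G/N$ by $\rho(\sigma)=\delta(x_0,\sigma(x_0))$. The two properties of $\delta$ noted above make $\rho$ a homomorphism. By Lemmas \ref{EL} and \ref{point}, its kernel is $Autf_L(\C)$. For each $g\in D^*$ there is $\sigma$ with $\sigma(x_0)=x_0g$, and then $c(x_0,\sigma(x_0))=g$. So $\rho$ is onto, and its inverse gives an epimorphism $r\colon G\to Gal_L(T)$ with kernel $N$.

The map $t(\sigma)\mapsto\st(c(x_0,\sigma(x_0)))$ is a continuous surjection from $Z$ to $G$. Its graph witnesses that $r$ is a presentation.

Let $a$ be the image of $x_0$ in the sort $P/\Lambda$. An automorphism $\sigma$ fixes $a$ iff $\sigma(x_0)\in x_0\Lambda^*$. So $\rho[Aut(\C/a)]=\varepsilon[\Lambda^*]=H/N$, that is, $H_a=H$.
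\epf

\section{Countable equivalence relations and Conjecture \ref{conjA}}

By Theorem \ref{thm1}, the first assertion of Theorem \ref{thm2} reduces to the following.

\begin{proposition}\label{gap}
Let $H$ be an admissible subgroup of a compact Polish group $G$. If $G/H$ is Borel reducible to a countable Borel equivalence relation, then $G/H\leq_BE_0$.
\end{proposition}

Admissibility is essential here. If $H$ is a non-abelian countable free subgroup of $G=SO(3)$, then $G/H$ is countable and not hyperfinite (see \cite{JKL}).

The first lemma is a version of a theorem of Feldman and Ramsay \cite{FR}. We include a proof.

\begin{lemma}\label{lc}
Let $H$ be a Borel subgroup of a compact Polish group $G$ such that $G/H$ is Borel reducible to a countable Borel equivalence relation. Then $H$ has a locally compact second countable group topology for which the inclusion into $G$ is continuous.
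\end{lemma}
\pf By the Feldman--Moore theorem, there is a Borel reduction $f\colon G\to Y$ to the orbit relation of a Borel action of a countable group $\Xi$. Let $\mu$ be the Haar measure on $G$, and choose a $\Xi$-quasi-invariant probability measure $\lambda$ on $Y$ with $f_*\mu\ll\lambda$. Disintegrate $\mu=\int\mu_y\,d\lambda(y)$, where $\mu_y$ is a finite measure, possibly zero, concentrated on $f^{-1}(y)$. Put $\nu_y=\sum_{\xi\in\Xi}\mu_{\xi y}$.

Fix $h\in H$, and write $\eta h$ for the image of a measure $\eta$ under right translation by $h$. Partition $G$ into Borel sets $G_\xi$ such that $f(gh)=\xi f(g)$ for $g\in G_\xi$. Then
$$\mu=\mu h=\int\sum_{\xi\in\Xi}\frac{d\xi_*\lambda}{d\lambda}(y)\;(\mu_{\xi^{-1}y}\rest G_\xi)h\;d\lambda(y),$$
and the integrand is concentrated on $f^{-1}(y)$. By uniqueness of disintegration, $\mu_y\ll\nu_yh$ for almost all $y$. Since $\nu_{\xi y}=\nu_y$ and $\lambda$ is quasi-invariant, $\nu_y\ll\nu_yh$ for almost all $y$.

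For Borel $B\subseteq H$, let $\nu(B)=\int\nu_{f(g)}(gB)\,d\mu(g)$. As $\nu_{f(g)}$ is concentrated on $gH$ and is non-zero for almost all $g$, the measure $\nu$ is non-zero. It is a countable sum of finite measures, so it is equivalent to a finite one. By the previous paragraph, $\nu(Bh^{-1})=0$ implies $\nu(B)=0$, for every $h\in H$. So Fact \ref{mackey} applies. The inclusion into $G$ is a Borel homomorphism of Polish groups, hence continuous.
\epf

We call a subset of $H$ {\em $H$-compact} if it is compact in this new topology. The two topologies agree on such a set.

\begin{lemma}\label{growth}
Let $H$ be an admissible subgroup of $G$ with a topology as in Lemma \ref{lc}. For every $H$-compact set $L$, the left Haar measure of $L^k$ is bounded by a polynomial in $k$.
\end{lemma}
\pf By Lemma \ref{basic}(ii), we can assume that $H$ is dense in $G$. Write $H=N\,\overline{\phi[\Lambda]}$, and let $H=\bigcup_nC_n$ with each $C_n$ being $H$-compact.

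\clm1 The $G$-conjugacy class of any $x\in N$ is $H$-compact.

\pfc1 The closed sets $\{g\in G:gxg^{-1}\in C_n\}$ cover $G$. By the Baire category theorem, one of them contains a non-empty open set $O$. Finitely many translates $h_iO$ with $h_i\in H$ cover $G$. So the conjugacy class, which is closed in $G$, is contained in the $H$-compact set $\bigcup_ih_iC_nh_i^{-1}$.
\epfc

\clm2 $H=NC$ for some $H$-compact set $C$.

\pfc2 Extend $\phi$ to a continuous map from $\beta\Lambda$ onto $\overline{\phi[\Lambda]}$. The defects of $\phi$ lie in a compact subset of $N$. So, taking limits, $\phi(pq)\in\phi(p)\phi(q)N$ for all $p,q\in\beta\Lambda$.

Let $\M$ be a minimal left ideal of $\beta\Lambda$. By the Baire category theorem, some set $\M\cap\phi^{-1}[C_n]$ has non-empty interior in $\M$. By minimality, finitely many of its translates by elements $b_i\in\Lambda$ cover $\M$. Thus $\phi[\M]\subseteq N\bigcup_i\phi(b_i)C_n$. Fix $q\in\M$. For every $p\in\beta\Lambda$ we have $pq\in\M$, so $\phi(p)\in N\phi[\M]\phi(q)^{-1}$. Hence $C=\bigcup_i\phi(b_i)C_n\phi(q)^{-1}$ works.
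\epfc

Enlarge $C$ to an $H$-compact neighborhood of $1$ such that the translates of its interior by elements of $N$ cover $H$. Then $L\cup C^2\subseteq FC$ for a finite $F\subseteq N$. Let $\Omega$ be the smallest normal subset of $G$ containing $F$. It is $H$-compact by Claim 1. From $C^2\subseteq\Omega C$ and normality we get $C^k\subseteq\Omega^{k-1}C$, and so
\begin{equation}\label{g1}
L^k\subseteq\Omega^kC^k\subseteq\Omega^{2k}C.
\end{equation}

Let $H^0$ be the identity component of $H$ in the new topology. By van Dantzig's theorem, there is an open subgroup $H_1\supseteq H^0$ with $H_1/H^0$ compact. The two topologies agree on $\Omega^2$. So $G$ has a closed conjugation-invariant neighborhood $O$ of $1$ such that $\Delta=\Omega^2\cap O$ is contained in $H_1$. The set $\Delta$ is $H$-compact and conjugation-invariant. By compactness, we can partition $\Omega$ into sets $\Omega_1,\dots,\Omega_s$ with $\Omega_i\subseteq x_i\Delta$ and $x_i\in\Omega$.

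We now argue as in Dicman's lemma on finite normal sets. Write a given element of $\Omega^k$ as $y_1\cdots y_k$ with $y_j\in\Omega_{i_j}$, choosing $(i_1,\dots,i_k)$ lexicographically least. This sequence is non-decreasing, because $y_jy_{j+1}$ can be rewritten as $y_{j+1}(y_{j+1}^{-1}y_jy_{j+1})$. So the element lies in $x_1^{n_1}\cdots x_s^{n_s}\Delta^k$, where $\sum_i n_i=k$. Thus
\begin{equation}\label{g2}
\Omega^k\mbox{ is covered by $(k+1)^s$ left translates of }\Delta^k.
\end{equation}

Finally, choose an $H$-compact $L'$ with $1\in L'$ and $H_1=H^0L'$. Put $L_0=H^0\cap L'\Delta(L')^{-1}$. Then $L'\Delta\subseteq L_0L'$, and so $\Delta^k\subseteq L_0^kL'$. By Fact \ref{FW}, $H^0$ is the product of some $\R^e$ and a compact group. So $L_0^k$ is covered by $O(k^e)$ left translates of a fixed $H$-compact set. Together with (\ref{g1}) and (\ref{g2}), this shows that $L^k$ is covered by $O(k^{s+e})$ left translates of a fixed $H$-compact set.
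\epf

\noindent{\em Proof of Proposition \ref{gap}.} Give $H$ the topology from Lemma \ref{lc}. Apply Fact \ref{lacunary} to its action on $G$ by right translations, obtaining $Y$ and $U$. Choose an $H$-compact neighborhood $U_1$ of $1$ with $U_1U_1^{-1}\subseteq U$. The sets $yU_1$, $y\in Y$, are pairwise disjoint. So $Y$ meets each coset in a countable set, and by the Lusin--Novikov theorem $G/H$ is Borel reducible to its restriction to $Y$.

Let $L_0\subseteq L_1\subseteq\dots$ be symmetric $H$-compact sets containing $U_1$, with union $H$. Let $\mathcal G_n$ be the Borel graph on $Y$ in which distinct $y,y'$ are adjacent when $y^{-1}y'\in L_n$. If $y'$ ranges over the ball of radius $k$ about $y$, the sets $y^{-1}y'U_1$ are disjoint subsets of $L_n^{k+1}$. By Lemma \ref{growth}, $\mathcal G_n$ has polynomial growth. The connectedness relation of $\bigcup_n\mathcal G_n$ is the restriction of $G/H$ to $Y$, so Fact \ref{union} finishes the proof.
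\epf

\noindent{\em Proof of Theorem \ref{thm2}.} The first assertion follows from Theorem \ref{thm1} and Proposition \ref{gap}. For the second, let $E_\infty$ be the orbit relation of the shift action of the free group $F_2$ on $2^{F_2}$. It is countable and $K_\sigma$, and it is not Borel reducible to $E_0$ \cite{JKL}. So it is a non-smooth $K_\sigma$ relation which is not Borel equivalent to any $F^a_L$.
\epf

Combining Theorem \ref{thm2} with the theorem of Kaplan, Miller and Simon, we obtain a trichotomy.

\begin{corollary}
Each of the following is either trivial, or Borel equivalent to $E_0$, or not Borel reducible to any countable Borel equivalence relation:\\
(i) $E_L\rest X$, for an $E_{KP}$-class $X$;\\
(ii) $Gal_0(T)$;\\
(iii) $J^{00}_\emptyset/J^{000}_\emptyset$, for a $\emptyset$-definable group $J$.
\end{corollary}
\pf If $E_L\rest X$ is non-trivial, then $E_0\leq_BE_L\rest X$ by \cite{KMS}. This gives (i). Case (ii) is the special case of a tuple enumerating a model, and (iii) reduces to (i) by \cite[Proposition 2.11]{KPS}.
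\epf

\section{New Borel cardinalities and Conjecture \ref{conjB}}

For an ideal $I$ on $\N$, let $E_I$ be the relation $x\triangle y\in I$ on $2^\N$. The relations $E_1$ and $E_2$ are the cases of the ideal $\mathrm{Fin}\times\emptyset$ and of the summable ideal.

\begin{corollary}\label{ideals}
Each of the following is Borel equivalent to $Gal_0(T)$, and to $F^a_L$ for a single element $a$, in some countable theory $T$:\\
(i) $E_I$, for any $F_\sigma$ ideal $I$ containing the finite sets; in particular $E_1$ and $E_2$;\\
(ii) $\ell^p$, for any $1\leq p<\infty$.\\
Consequently, the infinite subsets of $\N$, ordered by almost inclusion, embed into the Borel cardinalities of Lascar strong types.
\end{corollary}
\pf By Proposition \ref{realization} with $H=N$ and Lemma \ref{transfer}, it suffices to present each relation as $G/N$ with $N$ dense. In (i), $I$ is a dense $F_\sigma$ subgroup of $(2^\N,\triangle)$.

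In (ii), let $G$ be the countable power of the unit circle, and $N=\{x:\sum_n|x_n-1|^p<\infty\}$. The inclusion of the circle in $\R^2$ gives $G/N\leq_B\ell^p$. For the converse, put $\kappa(s)=\min(1,\max(0,s))$, and send $(x_n)_n$ to $(e^{i\kappa(x_n-k)})_{n\in\N,k\in\mathbb Z}$. This is a reduction, because $\sum_k|\kappa(x-k)-\kappa(y-k)|^p$ is always finite, is comparable to $|x-y|^p$ when $|x-y|\leq1$, and is at least $2^{-p}$ otherwise.

The last assertion follows from (i), since Mazur \cite{Maz} embedded this order into the relations $E_I$ for $F_\sigma$ ideals $I$.
\epf

To refute Conjecture \ref{conjB}, we need a quotient $G/N$ which becomes more complicated when we divide further by a closed subgroup. The example is modeled on the quotients of Hamming cubes by linear codes which, as Khot and Naor \cite{KN} showed, embed badly into $L_1$. We use a variant of the small-bias sets of \cite{AGHP}.

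\begin{example}\label{codes}\upshape
For $n\geq1$, let $k_n$ be the field with $4^n$ elements, and let $V_n$ be the additive group $k_n^{2^n}$. For $i=(s,y)\in I_n:=k_n^2$, put
$$v_n(i)=(y,ys,ys^2,\dots,ys^{2^n-1})\in V_n.$$
Let $G=\prod_n\F_2^{I_n}$ and $G'=\prod_nV_n$. Define a continuous homomorphism $\pi\colon G\to G'$ by $\pi(x)_n=\sum_{i\in I_n}x_n(i)v_n(i)$. Writing $|x_n|$ for the number of non-zero coordinates of $x_n$, let
$$N=\Big\{x\in G:\sum_n2^{-n}|x_n|<\infty\Big\},\qquad H=N+\ker\pi.$$
Then $N$ is a dense $F_\sigma$ subgroup of $G$, and $H$ is $N$-admissible.
\end{example}

\begin{proposition}\label{nonmono}
In Example \ref{codes}, $G/N\leq_B\ell^1$ but $G/H\nleq_B\ell^1$.
\end{proposition}
\pf Viewing $x_n(i)$ as the real number $0$ or $1$, the map $x\mapsto(2^{-n}x_n(i))_{n,i}$ reduces $G/N$ to $\ell^1$.

A non-trivial character of $V_n$ takes at $v_n(s,y)$ the value $(-1)^{\mathrm{Tr}(yQ(s))}$, where $Q$ is a non-zero polynomial over $k_n$ of degree less than $2^n$. Its average over $y$ is $1$ if $Q(s)=0$, and $0$ otherwise. Hence
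\begin{equation}\label{bias}
\mbox{its average over the vectors $v_n(i)$, $i\in I_n$, lies in }[0,2^{-n}].
\end{equation}
In particular, these vectors generate $V_n$, and $\pi$ is onto. Put $H'=\pi[N]$, a dense $F_\sigma$ subgroup of $G'$. By Fact \ref{section}, $G/H\sim_BG'/H'$.

As $0$ is among the $v_n(i)$, there are at most $|k_n|^{2j}$ sums of at most $j$ of them. So some element of $V_n$ needs at least $2^{n-1}$ summands. A sequence of such elements is not in $H'$. Thus $H'$ is a proper dense subgroup, and by Steinhaus's theorem it is null for the Haar measure $\mu$ of $G'$.

Let $\nu$ be the distribution of $(v_n(i_n))_n$, where the $i_n\in I_n$ are independent and uniform. Since $\sum_n2^{-n}<\infty$, $\nu$ is concentrated on $H'$. By (\ref{bias}), for each $l$ we have $|\int\chi\,d\nu|\leq2^{-l}$ for all characters $\chi$ of $G'$ outside a finite set $X_l$.

Suppose that $f=(f_j)_j\colon G'\to\R^\N$ is a Borel reduction of $G'/H'$ to $\ell^1$. Define
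$$\varphi_k(h)=\int\exp\Big(-\sum_{j\leq k}|f_j(g+h)-f_j(g)|\Big)\,d\mu(g).$$
Each $\varphi_k$ is continuous, because translation is continuous in measure. It is positive definite, because $e^{-|s-s'|}$ is a positive definite kernel on $\R$. So $\varphi_k=\sum_\chi a_{k,\chi}\chi$, with $a_{k,\chi}\geq0$ and $\sum_\chi a_{k,\chi}=\varphi_k(0)=1$. Since $\varphi_k\geq0$, we also have $a_{k,\chi}\leq\int\varphi_k\,d\mu$.

The functions $\varphi_k$ decrease to a function $\varphi$ which is positive on $H'$ and zero elsewhere. In particular, $\int\varphi_k\,d\mu\to0$. For all $k$ and $l$,
$$\int\varphi\,d\nu\leq\int\varphi_k\,d\nu\leq|X_l|\int\varphi_k\,d\mu+2^{-l}.$$
Letting first $k$ and then $l$ tend to infinity, we get $\int\varphi\,d\nu=0$. This is impossible, as $\nu(H')=1$.
\epf

\noindent{\em Proof of Theorem \ref{thm3}.} Apply Proposition \ref{realization} to Example \ref{codes}. Since $N$ is dense, $Gal_0(T)=Gal_L(T)$ and $F^a_L=E^a_L$. By Lemma \ref{transfer}, these have the Borel cardinalities of $G/N$ and $G/H$, respectively, and Proposition \ref{nonmono} applies. For the second sentence of Conjecture \ref{conjB}, let $b$ enumerate a countable model containing $a$. Then $E^b_L=F^b_L\sim_BGal_L(T)$.
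\epf

We end with what our methods leave open. The quasi-homomorphism in Definition \ref{admissible} is what the proof of Proposition \ref{structure} produces, and we do not know whether it can be straightened.

\begin{question}
Is every $F^a_L$ Borel equivalent to $G/NK$ for some compact Polish group $G$, normal $F_\sigma$ subgroup $N$ and closed subgroup $K$?
\end{question}

Also, we make no claim that the theories of Section 3 are tame, and they do not realize $G/N$ as a quotient of a definable group by its component $J^{000}$.

\begin{question}
Which of the Borel cardinalities in Theorem \ref{thm1} occur in NIP theories? Does every $G/N$ with $N$ dense occur as $J^{00}/J^{000}$ for a definable group $J$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AGHP} N. Alon, O. Goldreich, J. H\aa stad, R. Peralta, {\em Simple constructions of almost $k$-wise independent random variables}, Random Structures Algorithms 3 (1992), 289--304.

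\bibitem{BY} A. Bernshteyn, J. Yu, {\em Large-scale geometry of Borel graphs of polynomial growth}, arXiv:2302.04727.

\bibitem{CLPZ} E. Casanovas, D. Lascar, A. Pillay, M. Ziegler, {\em Galois groups of first order theories}, J. Math. Log. 1 (2001), 305--319.

\bibitem{CJMST} C. Conley, S. Jackson, A. Marks, B. Seward, R. Tucker-Drob, {\em Borel asymptotic dimension and hyperfinite equivalence relations}, Duke Math. J. 172 (2023); arXiv:2009.06721.

\bibitem{Di} J. Dixmier, {\em $C^*$-algebras}, North-Holland, 1977.

\bibitem{DJK} R. Dougherty, S. Jackson, A. S. Kechris, {\em The structure of hyperfinite Borel equivalence relations}, Trans. Amer. Math. Soc. 341 (1994), 193--225.

\bibitem{FR} J. Feldman, A. Ramsay, {\em Countable sections for free actions of groups}, Adv. Math. 55 (1985), 224--227.

\bibitem{GiNe} J. Gismatullin, L. Newelski, {\em $G$-compactness and groups}, Arch. Math. Logic 47 (2008), 479--501.

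\bibitem{Gl} S. Glasner, {\em Proximal flows}, Lecture Notes in Math. 517, Springer, 1976.

\bibitem{Hr} E. Hrushovski, {\em Beyond the Lascar group}, arXiv:2011.12009.

\bibitem{JKL} S. Jackson, A. S. Kechris, A. Louveau, {\em Countable Borel equivalence relations}, J. Math. Log. 2 (2002), 1--80.

\bibitem{KMS} I. Kaplan, B. Miller, P. Simon, {\em The Borel cardinality of Lascar strong types}, J. London Math. Soc. 90 (2014), 609--630.

\bibitem{Ke} A. S. Kechris, {\em Countable sections for locally compact group actions}, Ergodic Theory Dynam. Systems 12 (1992), 283--295.

\bibitem{KN} S. Khot, A. Naor, {\em Nonembeddability theorems via Fourier analysis}, Math. Ann. 334 (2006), 821--852.

\bibitem{KP} K. Krupi\'nski, A. Pillay, {\em Generalized locally compact models for approximate groups}, arXiv:2310.20683.

\bibitem{KPR} K. Krupi\'nski, A. Pillay, T. Rzepecki, {\em Topological dynamics and the complexity of strong types}, Israel J. Math. 228 (2018), 863--932.

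\bibitem{KPS} K. Krupi\'nski, A. Pillay, S. Solecki, {\em Borel equivalence relations and Lascar strong types}, J. Math. Log. 13 (2013); arXiv:1204.3485.

\bibitem{KR} K. Krupi\'nski, T. Rzepecki, {\em Galois groups as quotients of Polish groups}, J. Math. Log. 20 (2020), 2050018.

\bibitem{Ma} G. W. Mackey, {\em Borel structure in groups and their duals}, Trans. Amer. Math. Soc. 85 (1957), 134--165.

\bibitem{Maz} K. Mazur, {\em A modification of Louveau and Veli\v{c}kovi\'c's construction for $F_\sigma$-ideals}, Proc. Amer. Math. Soc. 128 (2000), 1475--1479.

\bibitem{Ro} P. Rolli, {\em Quasi-morphisms on free groups}, arXiv:0911.4234.

\bibitem{Rz} T. Rzepecki, {\em Bounded invariant equivalence relations}, Ph.D. thesis, arXiv:1810.05113.

\bibitem{Zi} M. Ziegler, {\em Introduction to the Lascar group}, in: Tits buildings and the model theory of groups, London Math. Soc. Lecture Note Ser. 291, Cambridge Univ. Press, 2002, 279--298.

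\end{thebibliography}

\end{document}
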